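\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,yhmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bX}{\mathbf{X}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\Dc}{\wideparen{\mathcal{D}}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
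\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{\textsc{Characteristic varieties of coadmissible $\mD$-modules on rigid analytic spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We attach a characteristic variety to every coadmissible equivariant $\mD$-module on a smooth rigid analytic space of any dimension. It is a closed conic subset of the Berkovich cotangent bundle. For a pure module without group action, we prove that it is a Zariski closed involutive subvariety as soon as it has the least possible dimension. This yields a category of holonomic modules with Lagrangian characteristic cycles, finite length and duality. Involutivity can fail in the presence of an infinite $p$-adic Lie group.
\end{abstract}
\textbf{Key words}: Rigid analytic varieties, coadmissible $\mD$-modules, characteristic variety, involutivity, holonomicity.
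\tableofcontents

\section{Introduction}

The basic invariant of a coherent $\mD_X$-module on a complex manifold $X$ is its characteristic variety, a conic analytic subset of $T^*X$. It is involutive, by a theorem of Sato--Kawai--Kashiwara \cite{SKK} for which Gabber gave an algebraic proof \cite{Ga}. Holonomic modules are those whose characteristic variety has dimension at most $\dim X$. They have Lagrangian characteristic cycles, they are locally of finite length, and they are generically integrable connections.

\vskip5pt
Now let $\bX$ be a smooth rigid analytic space of dimension $d$ over a discretely valued field $K$ of mixed characteristic. Ardakov and Wadsley \cite{AW2} constructed the sheaf $\Dc$ of infinite order differential operators on $\bX$ and the category $\mC_{\bX}$ of coadmissible $\Dc$-modules. For a $p$-adic Lie group $G$ acting continuously on $\bX$, Ardakov \cite{Ar1} constructed the equivariant category $\mC_{\bX/G}$. An operator of infinite order has no principal symbol. A coadmissible module is a limit of modules over Banach algebras, and the supports of their reductions need not stabilize. For this reason Ardakov--Bode--Wadsley \cite{ABW} and Schmidt--Vu \cite{SV} define the dimension $d(\mM)$ homologically, and call $\mM$ weakly holonomic if $d(\mM)\le d$. Such modules can have infinite length. Both papers point out that a theory of characteristic varieties is missing.

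\vskip5pt
On curves, Hallopeau \cite{Ha} has constructed a characteristic variety by microlocalization, together with characteristic cycles for a class of modules of finite length. In higher dimension, Reichardt \cite{Re} used Hilbert polynomials to prove finite length for the modules obtained by completing a holonomic $\mD$-module. Bode \cite{Bo} defines holonomicity through stability under functors, see also \cite{BW}. The purpose of this article is to construct the characteristic variety in all dimensions and to prove an involutivity theorem for it.

\vskip5pt
Section \ref{sec2} collects results on completed Weyl algebras. The construction is given in section \ref{sec3}. It is modelled on semiclassical wave front sets and on the microsupport of \cite{KS}. Take a classical point $z\in T^*\bX$ and small scalars $\rho,\hbar$ with $\hbar$ small compared to $\rho^2$. In local coordinates, the substitution
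\[x=x(z)+\rho u,\qquad \hbar\partial=\xi(z)+\rho v\]
maps $\Dc$ to a completed Weyl algebra in $u,v$. We call $(z,\rho,\hbar)$ an \emph{occupied cell} if $\mM$ survives this base change. The characteristic variety $\Ch(\mM)$ is the set of limit points, in the Berkovich space of $T^*\bX$, of the centres of occupied cells as $\rho\to0$. Any subset of a Berkovich space has a dimension, which for subvarieties is the usual one. We assume throughout that $\bX$ is quasi-compact and separated. The first result is the following, cf. \ref{basic} and \ref{extension}.

\vskip5pt
\textbf{Theorem 1.} {\it For $\mM\in\mC_{\bX/G}$ the set $\Ch(\mM)$ is closed, conic, $G$-stable and additive in exact sequences. If $\mM\neq0$, then $\dim\Ch(\mM)\ge\max\{d(\mM),d\}$. If $G=1$ and $\mM$ is the completion of a coherent $\mD_{\bX}$-module, then $\Ch(\mM)$ is the usual characteristic variety of that module.}

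\vskip5pt
Nothing in the definition suggests that $\Ch(\mM)$ should be a variety. Our main result, proved in section \ref{sec4}, says that it is one whenever its dimension is minimal, cf. \ref{main}.

\vskip5pt
\textbf{Theorem 2.} {\it Let $\mM\in\mC_{\bX}$ be pure of dimension $\delta$, and suppose that $\dim\Ch(\mM)=\delta$. Then $\Ch(\mM)$ is a Zariski closed involutive subvariety of $T^*\bX$ of pure dimension $\delta$.}

\vskip5pt
The analyticity is in the spirit of the theorems of Stoll \cite{St} and Bishop \cite{Bi}. We obtain the equations of $\Ch(\mM)$ as limits of characteristic polynomials, which are defined modulo higher and higher powers of a uniformiser. The involutivity comes from a quantitative form of Gabber's trace argument. The multiplicity that occurs in the trace may be divisible by $p$, so the essential point is that it does not change as the cell shrinks.

\vskip5pt
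We can now copy the classical definition and call $\mM$ \emph{holonomic} if $\dim\Ch(\mM)\le d$. In section \ref{sec5} we deduce the following, cf. \ref{connection} and \ref{holonomic}.

\vskip5pt
\textbf{Theorem 3.} {\it The holonomic objects of $\mC_{\bX}$ form a Serre subcategory of the weakly holonomic ones, and it is stable under duality. Every holonomic object has a Lagrangian characteristic cycle, has finite length, and is an integrable connection on a dense Zariski open subset.}

\vskip5pt
By Theorem 1 this contains the finite length theorem of \cite{Re}. It also applies to analytic versions of Harish-Chandra sheaves, for which no algebraic model is given, cf. \ref{HC}. Section \ref{sec6} ends with the equivariant case, cf. \ref{induction} and \ref{counter}.

\vskip5pt
\textbf{Theorem 4.} {\it If $P\le G$ is closed and co-compact, then $\Ch(\ind_P^G\mN)=G\cdot\Ch(\mN)$ for all $\mN\in\mC_{\bX/P}$. In particular, geometric induction preserves holonomicity. For $G=\mathbb{Z}_p$ acting on a bidisc, there are holonomic modules whose characteristic variety is not Zariski closed, and holonomic modules whose characteristic variety is not involutive.}

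\vskip5pt
So the hypothesis $G=1$ cannot be dropped from Theorem 2. We do not study general direct and inverse images, and we do not compare our holonomic modules with those of \cite{Bo}.

\vskip7pt
\textbf{Notation}: The valuation ring of $K$ is $\mR$, with uniformiser $\pi$ and residue field $k$ of characteristic $p$. A bar denotes reduction modulo $\pi$. The letter $L$ denotes a finite extension of $K$, which may be enlarged when convenient. The grade of a module $N$ over a ring $W$ is $j(N)=\min\{i:\Ext^i_W(N,W)\neq0\}$. Subsets of rigid spaces are subsets of the associated Berkovich spaces \cite{Be}. The dimension of a point $z$ is the transcendence degree over $k$ of the residue field of $\mathcal H(z)$, plus the rational rank of $|\mathcal H(z)^\times|/|K^\times|$. The dimension of a subset is the supremum of the dimensions of its points.

\section{Weyl algebras and coadmissible equivariant $\mD$-modules}\label{sec2}

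\subsection{Algebraic preparations}

Let $\mC$ be a flat commutative $\mR$-algebra topologically of finite type, let $C=\mC[1/\pi]$, and let $q$ be an alternating $r\times r$ matrix over $\pi\mC$. Let $\mW=\mC\langle w\rangle_q$ be the $\pi$-adic completion of the $\mC$-algebra with generators $w_1,\dots,w_r$ and relations $[w_i,w_j]=q_{ij}$. We call $\mW$ and $W=\mW[1/\pi]$ \emph{Weyl algebras}. Their elements are convergent series in ordered monomials. They are noetherian, and $\overline{\mW}=\overline{\mC}[w]$.

In this subsection $N$ is a finitely generated $W$-module. A \emph{lattice} is a finitely generated $\mW$-submodule $\Lambda$ spanning $N$. The support of $\overline\Lambda$ in $\Spec\overline{\mW}$ does not depend on $\Lambda$, and we denote it by $\Supp N$.

\begin{theorem}[Ardakov--Wadsley]\label{AW}
\begin{itemize}
\item[(i)] If $\mC=\mO_L$, then $W$ is Auslander regular and $j(N)$ is the codimension of $\Supp N$.
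\item[(ii)] If $W=K\langle x,\pi^n\partial\rangle$ with $x=(x_1,\dots,x_d)$ and $n\ge1$, and if $N\neq0$, then $\dim\Supp N\ge d$.
\item[(iii)] If $N$ is simple, then every element of $C$ acts on $N$ by an endomorphism algebraic over $K$.
\end{itemize}
\end{theorem}
\begin{proof}
Parts (i) and (ii) are \cite[Thm. 3.3, Cor. 7.4]{AW1}. The affinoid Quillen lemma \cite[Thm. D, Cor. 8.6]{AW1} says that endomorphisms of simple modules are algebraic over $K$, for an almost commutative affinoid algebra with commutative Gorenstein slice. Now $W$ is a quotient of such an algebra. Namely, take the completed enveloping algebra of the $\mR$-Lie algebra spanned by the $w_i$ and by central elements $c_{ij},t_l$, with $[w_i,w_j]=\pi c_{ij}$, and send the $t_l$ to topological generators of $\mC$.
\end{proof}

\begin{lemma}\label{flat}
A homomorphism $\mW\to\mW'$ of Weyl algebras makes $W'$ left and right flat over $W$ in each of the following cases.
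\begin{itemize}
\item[(i)] It is flat modulo $\pi$. In this case $\mW'\otimes_{\mW}\Lambda$ is a lattice in $W'\otimes_WN$.
\item[(ii)] Both algebras are defined over $\mC$, and the map is $w\mapsto w_0+gw'$ with $w_0\in\mC^r$ and $g\in M_r(\mC)\cap GL_r(C)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) We have $\Tor_1^{\mW}(\overline{\mW}',\Lambda)=\Tor_1^{\overline{\mW}}(\overline{\mW}',\overline\Lambda)=0$. Hence $\pi$ is injective on $\mW'\otimes\Lambda$ and surjective on $\Tor_1^{\mW}(\mW',\Lambda)$. The latter vanishes by Nakayama's lemma.

(ii) We follow the method of \cite[5.3]{Em}. View $w'=g^{-1}(w-w_0)$ inside $W$. The commutators $[w'_i,w_j]$ and $[w'_i,w'_j]$ lie in $\mC$. So $\mW_1=\sum_\alpha\mW w'^\alpha$ is a ring with $\mW_1[1/\pi]=W$. For the filtration by degree in $w'$, its graded ring is generated over $\mW$ by finitely many central elements. Hence $\mW_1$ is noetherian. In the sequence $\mC[w']/\pi^n\to\mW_1/\pi^n\to\mW'/\pi^n$, the first map is surjective and the composite is bijective. Thus $\mW'$ is the $\pi$-adic completion of $\mW_1$, and so is flat over it.
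\end{proof}

The next lemma is a Nullstellensatz: supports are detected on small polydiscs around classical points.

\begin{lemma}\label{null}
Let $0\ne\epsilon\in\pi\mR$ be such that $q$ has entries in $\pi\epsilon^2\mC$. Let $f\in\mC[w]$ be a commutative polynomial whose reduction does not vanish identically on $\Supp N$. Then there are a homomorphism $s:\mC\to\mO_L$ and a point $w_0\in\mO_L^r$ with $|f(s,w_0)|=1$, such that the base change of $N$ along
\[W\longrightarrow L\langle w'\rangle_{s(q)/\epsilon^2},\qquad w\mapsto w_0+\epsilon w',\]
is non-zero.
\end{lemma}
\begin{proof}
Let $z=(z_1,\dots,z_r)$ be commuting variables. Put $\mC'=\mC\langle z,1/f(z)\rangle$ and $\mW'=\mC'\langle w'\rangle_{q/\epsilon^2}$. Modulo $\pi$, the homomorphism $w\mapsto z+\epsilon w'$ is a localization at $f$ followed by a polynomial extension. By Lemma \ref{flat}(i), $N'=W'\otimes_WN$ has a lattice with non-zero reduction. By Theorem \ref{AW}(iii), a simple quotient of $N'$ is killed by a maximal ideal of $C'$. This ideal defines $s$ and $w_0$.
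\end{proof}

A module $N$ over a noetherian ring $W$ is called \emph{$c$-pure} if it embeds into $\Ext^c_W(\Ext^c_W(N,W),W)$. This property is preserved by two-sided flat base change.

\begin{lemma}\label{pure}
Suppose that $\overline{\mC}$ is Cohen--Macaulay, that $N$ is $c$-pure, and that $\Supp N$ has codimension $\ge c$. Then $N$ has a lattice $\Lambda$ such that all associated primes of $\overline\Lambda$ have codimension $c$. In particular $N=0$ if $\Supp N$ has codimension $>c$.
\end{lemma}
\begin{proof}
Let $\Lambda_0$ be a lattice in $N$. Since $\Ext^c_{\mW}(\Lambda_0,\mW)/\pi$ embeds into $\Ext^c_{\overline{\mW}}(\overline\Lambda_0,\overline{\mW})$, the module $N'=\Ext^c_W(N,W)$ has support inside $\Supp N$. Let $\Lambda'$ be a lattice in $N'$ and put $\Lambda''=\Ext^c_{\mW}(\Lambda',\mW)$. We have $\Ext^{c-1}_{\overline{\mW}}(\overline\Lambda',\overline{\mW})=0$. So $\Lambda''$ has no $\pi$-torsion, and $\overline\Lambda''$ embeds into
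\[\Ext^c_{\overline{\mW}}(\overline\Lambda',\overline{\mW})\cong\mathrm{Hom}_{\overline{\mW}}(\overline\Lambda',\overline{\mW}/(f_1,\dots,f_c)).\]
Here $f_1,\dots,f_c$ is a regular sequence killing $\overline\Lambda'$. All associated primes of this module have codimension $c$. Take $\Lambda=N\cap\Lambda''$. Its reduction embeds into $\overline\Lambda''$.
\end{proof}

\begin{lemma}\label{rank}
Let $\Sp C$ be smooth and connected. Let $D\to W$ be a ring homomorphism such that $W/\fm W$ is right flat over $D$ for every maximal ideal $\fm\subset C$. Suppose that $N=W\otimes_DM$ is finitely generated over the Weyl algebra $W'\subset W$ generated by some of the variables. Then the rank of $N/\fm N$ over $W'/\fm W'$ is independent of $\fm$.
\end{lemma}
\begin{proof}
The $\fm$-adic filtration of $W'$ is separated, and its graded ring is a polynomial ring over the domain $W'/\fm W'$. Hence $W'$ is a noetherian domain. Moreover, vectors over $W'$ which are independent modulo $\fm$ are independent. So the rank of a matrix can only drop modulo $\fm$.

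As $W$ is flat over $C$, the module $\Tor_1^C(C/\fm,N)$ is a quotient of $\Tor_1^D(W/\fm W,M)=0$. Therefore a finite free presentation $F_2\to F_1\to F_0\to N$ over $W'$ remains exact at $F_1$ modulo $\fm$. The ranks of the two matrices add up to the rank of $F_1$, both before and after reduction. So neither drops, and $N/\fm N$ has the same rank as $N$.
\end{proof}

Here is the quantitative form of the trace argument of \cite{Ga}.

\begin{lemma}\label{trace}
Let $\mC=\mO_L$, split the variables as $w=(a,b)$, and suppose that $\Supp N\subset\{b=0\}$. Then $N$ is finitely generated over the Weyl algebra $W'$ in the variables $a$. Its rank $\ell$ equals the length of $\Lambda/\pi_L\Lambda$ at the generic point of $\{b=0\}$, where $\pi_L$ is a uniformiser of $L$. Moreover
\[|\ell\cdot[b_i,b_j]|\le\kappa:=\max_{l,m}|[a_l,w_m]|\qquad\text{for all }i,j.\]
\end{lemma}
\begin{proof}
The module $\overline\Lambda$ is finite over $\overline{\mW}'$, so $\Lambda$ is finite over $\mW'$ by completeness. The Gauss norm on $W'$ is multiplicative and extends to its skew field of fractions. The valuation ring $\mathcal Q$ of this skew field is the Ore localization of $\mW'$ at the elements of norm one, and has uniformiser $\pi_L$. Hence $\mathcal Q\otimes_{\mW'}\Lambda$ is free of rank $\ell$. This gives the formula for the length.

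The derivation $\theta_i=[b_i,-]$ extends to $\mathcal Q$. By the Leibniz rule, $|[\alpha,\beta]|\le\kappa$ and $|\theta_i(\alpha)|\le\kappa$ for $\alpha,\beta\in\mathcal Q$. The operator $b_i$ extends to $\mathcal Q\otimes\Lambda$, compatibly with $\theta_i$. Let $B_i\in M_\ell(\mathcal Q)$ be the matrix whose rows are the images of a basis. Then
\[[b_i,b_j]\cdot\mathrm{Id}=\theta_i(B_j)-\theta_j(B_i)+B_jB_i-B_iB_j.\]
The trace of the right hand side is a sum of values of $\theta_i,\theta_j$ and of commutators in $\mathcal Q$. So it has norm at most $\kappa$.
\end{proof}

\subsection{Charts and Banach completions}

From now on $\bX$ is smooth, quasi-compact, separated and of pure dimension $d\ge1$, and $G$ acts continuously on $\bX$. Let $\bB=\Sp K\langle x_1,\dots,x_d\rangle$. A \emph{chart} is an affinoid subdomain $\bU=\Sp A$ with a finite \'etale morphism $x:\bU\to\bB$. The following trick is taken from Achinger \cite{Ach}. It shows that $\bX$ has a finite covering by charts, and that affinoid subdomains of charts carry charts.

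\begin{lemma}
If $\Omega^1(\bU)$ has a basis $dx'_1,\dots,dx'_d$, then $\bU$ carries a chart.
\end{lemma}
\begin{proof}
We may assume that the $x_i'$ lie in an affine formal model $\mathcal A$. Choose $y_1,\dots,y_d\in\mathcal A$ such that $\overline{\mathcal A}$ is finite over $k[y]$, and put $x_i=\pi x'_i+y_i^{p^m}$. Then $x$ is finite, because it is so modulo $\pi$. For large $m$, the forms $dx_i=\pi dx_i'+p^my_i^{p^m-1}dy_i$ are again a basis.
\end{proof}

Let $\partial_i$ be the derivations dual to the $dx_i$, and let $\xi_i$ be their symbols. For large $n$ we have the noetherian Banach algebras
\[D_n=D_n(\bU)=\Big\{\sum_\alpha a_\alpha(\pi^n\partial)^\alpha: a_\alpha\in A,\ a_\alpha\to0\Big\},\qquad\Dc(\bU)=\varprojlim D_n.\]
The algebra $D_n(\bB)$ is a Weyl algebra, and $D_n(\bU)$ is finite projective over it on both sides. The trace of $A$ over $K\langle x\rangle$ commutes with the $\partial_i$. Applied to coefficients, it gives a bimodule map $D_n(\bU)\to D_n(\bB)$ which induces a perfect pairing. Hence, for left or right $D_n(\bU)$-modules $N$,
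\begin{equation}\label{frob}
\Ext^i_{D_n(\bU)}(N,D_n(\bU))\cong\Ext^i_{D_n(\bB)}(N,D_n(\bB)).
\end{equation}
So grade and $c$-purity may be computed over $D_n(\bB)$.

Let $\mM\in\mC_{\bX/G}$. By \cite[Section 3]{Ar1}, $\mM(\bU)$ is coadmissible over $\Dc(\bU,H)=\varprojlim D_n\rtimes_{J_n}H$ for every small enough compact open subgroup $H$. If $J$ is small enough in terms of $n$, then $D_n=D_n\rtimes_JJ$ occurs in such a presentation of $\Dc(\bU,J)$. An element of $J$ is mapped to the exponential of its logarithm, which is a vector field. We put
\[M_{n,J}=D_n\otimes_{\Dc(\bU,J)}\mM(\bU),\]
and write $M_n$ if $G=1$. This is a finitely generated $D_n$-module which depends exactly on $\mM$. For $J$ small enough, $D_n\otimes_{D_{n+1}}M_{n+1,J}=M_{n,J}$. For $J'\subset J$, the map $M_{n,J'}\to M_{n,J}$ is surjective. The modules $M_{n,J_n}$ are the Banach completions of $\mM(\bU)$. By \cite[Sections 3, 4]{SV} and \cite[Lemma 8.4]{ST}, if $\mM(\bU)\ne0$ then $d(\mM(\bU))=2d-j(M_{n,J_n})$ for large $n$, and the Ext functors $E^i$ of \cite{SV} satisfy $E^i(\mM)_{n,J}=\Ext^i_{D_n}(M_{n,J},D_n)$.

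\section{Characteristic varieties of coadmissible equivariant $\mD$-modules}\label{sec3}

\subsection{Boxes and cells}

Fix a chart $\bU$. Choose $0<r_0<1$ such that the Taylor series of all elements of $A$, at all classical points, converge on the polydisc of radius $r_0$. The preimage in $\bU$ of such a polydisc in $\bB$ then splits, over some $L$, into a disjoint union of copies of it. Let $\Omega$ be the matrix of commutators of $(x,\partial)$.

\begin{definition}
A \emph{box} is a triple $\fb=(z,g,\hbar)$ with $z\in T^*\bU(L)$, $g\in GL_{2d}(L)$ and $\hbar\in L^\times$, such that $\|g\|\le r_0$ and $q=\hbar\,g^{-1}\Omega\,{}^tg^{-1}$ has entries in $\pi\mO_L$. If $g=\rho\cdot\mathrm{Id}$, we call $\fb=(z,\rho,\hbar)$ a \emph{cell} of centre $z$ and radius $|\rho|$.
\end{definition}

Put $W_\fb=L\langle w\rangle_q$. For large $n$ there is a homomorphism
\[D_n\longrightarrow W_\fb,\qquad (x,\hbar\partial)\mapsto (x,\xi)(z)+gw,\]
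which is defined on $A$ by Taylor's formula. The same formula applies when $z,g,\hbar$ depend analytically on a point of a reduced affinoid $S$. It then gives a Weyl algebra over $\mO(S)^\circ$. We put
\[M_{\fb,J}=W_\fb\otimes_{D_n}M_{n,J},\]
and call $\fb$ \emph{occupied} if $M_{\fb,J}\neq0$ for some $J$, and hence for all smaller ones.

We think of $\fb$ as the polydisc $z+g\cdot\{|w|\le1\}$. Suppose that $\fb'$ has the same $\hbar$ and that its polydisc lies in that of $\fb$. Then $M_{\fb',J}$ is a base change of $M_{\fb,J}$. So a box which contains an occupied box is occupied.

\begin{lemma}\label{boxes}
\begin{itemize}
\item[(i)] Let $\fb$ be a box for $\bB$ with $\|g\|\le r_0$, and let $\fb_1,\dots,\fb_m$ be its lifts to $\bU$. For every $D_n(\bU)$-module $N$,
\[W_\fb\otimes_{D_n(\bB)}N=\bigoplus_iW_{\fb_i}\otimes_{D_n(\bU)}N.\]
\item[(ii)] For every box $\fb$ of $\bU$ and large $n$, the algebra $W_\fb$ is left and right flat over $D_n(\bU)$.
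\end{itemize}
\end{lemma}
\begin{proof}
Since the covering splits over the polydisc, we have
\[W_\fb\otimes_{D_n(\bB)}D_n(\bU)=W_\fb\otimes_{K\langle x\rangle}A=\bigoplus_iW_{\fb_i}.\]
This proves (i). By Lemma \ref{flat}, $W_\fb$ is flat over $D_n(\bB)$. So each summand is flat over $D_n(\bU)$. The other side is symmetric.
\end{proof}

\begin{lemma}\label{change}
Let $(\bU,x)$ and $(\bU',x')$ be charts with $\bU'\subset\bU$, and let $V\subset T^*\bU'$ be affinoid. There is $\lambda\in K^\times$ with the following property. If $z\in V$, $\rho$ is small enough and $(z,\rho,\hbar)$ is occupied in one of the two charts, then $(z,\lambda\rho,\hbar)$ is occupied in the other.
\end{lemma}
\begin{proof}
For small $\rho$ the Taylor map at $z$ factors through $\mO(\bU')$, so both cells can be tested on $\mM(\bU')$. Let $\fb=(z,\rho,\hbar)$ in the chart $x$. Write $\partial'_i=\sum a_{ij}\partial_j$, so that $\xi'_i=\sum a_{ij}\xi_j$. The elements $x'_i-x'_i(z)$ and $\hbar\partial'_i-\xi'_i(z)$ of $W_\fb$ have norm $O(|\rho|)$, uniformly for $z\in V$. So the map to $W_\fb$ factors through the Weyl algebra of $(z,\lambda\rho,\hbar)$ in the chart $x'$, for a fixed $\lambda$. The converse is symmetric.
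\end{proof}

\subsection{Definition and first properties}

\begin{definition}
Let $S_r\subset T^*\bU$ be the closure of the set of centres of occupied cells of radius $\le r$. Put $\Ch_{\bU}(\mM)=\bigcap_{r>0}S_r$. The \emph{characteristic variety} $\Ch(\mM)\subset T^*\bX$ is the union of the sets $\Ch_{\bU}(\mM)$ over a finite covering by charts.
\end{definition}

By Lemma \ref{change}, and since closure commutes with finite unions, this does not depend on the covering or on the coordinates. The definition for right modules is the same. Compactness gives the following principle.

\begin{itemize}
\item[$(*)$] Let $V\subset T^*\bU$ be compact, and let $O$ be an open set containing $V\cap\Ch_{\bU}(\mM)$. Then every occupied cell with centre in $V$ and small enough radius has its centre in $O$.
\end{itemize}

Let $\bT=\{|\xi|\le1\}$ and $\bT^-=\{|\xi|<1\}$ inside $T^*\bU$. The functions $(x,\xi)$ define a reduction map $\bT\to\mathbb A^{2d}_k$. Let $\overline Z$ be the Zariski closure of the image of $\Ch_{\bU}(\mM)\cap\bT$.

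\begin{pro}\label{support}
We have $\dim\overline Z\le\dim\Ch_{\bU}(\mM)$. There is $n_0$ with the following property. Let $\mC$ be as in section \ref{sec2} and let $\hbar\in\pi^{n_0}\mC$ be invertible in $C$. Let $W_\hbar$ be the Weyl algebra over $\mC$ generated by $x$ and $\xi=\hbar\partial$. Then, for all large $m$ and all $J$,
\[\Supp\big(W_\hbar\otimes_{D_m(\bB)}M_{m,J}\big)\subset\Spec\overline{\mC}\times\overline Z.\]
\end{pro}
\begin{proof}
Let $\eta$ be a generic point of $\overline Z$. As $f$ runs through the polynomials over $\mR$ with $\overline f(\eta)\neq0$, the compact sets $\Ch_{\bU}(\mM)\cap\bT\cap\{|f|=1\}$ have the finite intersection property. A common point reduces to $\eta$. This proves the inequality.

Let $f_1,\dots,f_l$ lift generators of the ideal of $\overline Z$. By $(*)$ there is $0\neq\epsilon\in\pi\mR$, with $|\epsilon|\le r_0$, such that all $|f_i|<1$ at the centre of every occupied cell in $\bT$ of radius $|\epsilon|$. Choose $n_0$ with $\pi^{n_0}\in\pi\epsilon^2\mR$. If some $\overline f_i$ did not vanish on the support, then Lemmas \ref{null} and \ref{boxes}(i) would give such a cell with $|f_i|=1$.
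\end{proof}

\begin{theorem}\label{basic}
Let $\mM\in\mC_{\bX/G}$.
\begin{itemize}
\item[(i)] $\Ch(\mM)$ is closed, $G$-stable, and stable under scaling by $K^\times$.
\item[(ii)] If $0\to\mM'\to\mM\to\mM''\to0$ is exact, then $\Ch(\mM)=\Ch(\mM')\cup\Ch(\mM'')$.
\item[(iii)] $\Ch(\mM)=\bigcup_i\Ch(E^i(\mM))$.
\item[(iv)] If $\mM\ne0$, then $\dim\Ch(\mM)\ge\max\{d(\mM),d\}$.
\end{itemize}
\end{theorem}
\begin{proof}
(i) The group $G$ carries charts to charts and occupied cells to occupied cells. For $\lambda\in K^\times$, the cell $(z,\rho,\hbar)$ gives the same module as the box $(\lambda z,\mathrm{diag}(\rho,\lambda\rho),\lambda\hbar)$. That box lies in a cell of centre $\lambda z$ and radius $\max(1,|\lambda|)|\rho|$.

(ii) This follows from Lemma \ref{boxes}(ii).

(iii) By flatness, $E^i(\mM)_{\fb,J}=\Ext^i_{W_\fb}(M_{\fb,J},W_\fb)$. These groups vanish for $i>2d$, and a non-zero module has finite grade, by Theorem \ref{AW}(i).

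(iv) Take a chart with $\mM(\bU)\neq0$, and apply Proposition \ref{support} with $\mC=\mR$ and $\hbar=\pi^n$. For large $n$, the non-zero $D_n(\bB)$-module $M_{n,J_n}$ has support in $\overline Z$. Now use Theorem \ref{AW}(i),(ii) and \eqref{frob}.
\end{proof}

\section{Analyticity and involutivity}\label{sec4}

In this section $G=1$. We call $\mM$ \emph{pure of dimension $\delta$} if, for every chart $\bU$, every non-zero coadmissible submodule of $\mM(\bU)$ has dimension $\delta$. Put $c=2d-\delta$.

For such $\mM$, the modules $M_n$ are $c$-pure for large $n$. Indeed, the rings $D_n$ are Auslander--Gorenstein \cite[Thm. 4.3]{ABW} and $j(M_n)\ge c$. So there is a biduality map $M_n\to\Ext^c(\Ext^c(M_n,D_n),D_n)$, whose kernel has grade $>c$ \cite{Bj}. These kernels commute with flat base change. They therefore define a coadmissible submodule, which must vanish by purity.

\subsection{Construction of analytic equations}

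\begin{pro}\label{equations}
Let $\mM$ be pure of dimension $\delta$, and let $\bU$ be a chart with $\dim\overline Z\le\delta$. Then $\Ch_{\bU}(\mM)\cap\bT^-$ is contained in a Zariski closed subset of $\bT$ of dimension $\le\delta$.
\end{pro}
\begin{proof}
Write $w=(x,\xi)$. By Noether normalization there are $y_1,\dots,y_\delta\in\mR[w]$ such that $y:\overline Z\to\mathbb A^\delta_k$ is finite. We will find an integral equation over $\mR\langle y\rangle$ for each $w_j$.

\vskip3pt
\emph{Step 1: a lattice over an annulus.} Let $\mC=\mR\langle s,t\rangle/(st-\pi)$. For large $n$, let $\mW_n$ be the Weyl algebra of Proposition \ref{support} for $\hbar=\pi^ns$. Thus $\hbar$ runs through the annulus $|\pi|^{n+1}\le|\hbar|\le|\pi|^n$. Put
\[N_n=W_n\otimes_{D_{n+1}(\bB)}M_{n+1}.\]
Since $\pi^{n+1}\partial=t\xi$, the two parts of Lemma \ref{flat} show that $W_n$ is flat over $D_{n+1}(\bB)$. So $N_n$ is $c$-pure. Its support lies in $\Spec\overline{\mC}\times\overline Z$, which has codimension $\ge c$. Choose a lattice $\Lambda_n$ as in Lemma \ref{pure}.

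The ring $\mW_n/\pi^n$ is commutative. So $\Lambda_n/\pi^n$ is a module over
\[E=(\mC/\pi^n)[Y_1,\dots,Y_\delta],\]
with $Y_i$ acting as $y_i$. It is finitely generated, because $y$ is finite on $\overline Z$. The associated primes of $\overline\Lambda_n$ have dimension $\delta+1=\dim E$. Hence $\overline\Lambda_n$ is torsion-free over the reduced ring $\overline E=k[s,t,Y]/(st)$.

\vskip3pt
\emph{Step 2: characteristic polynomials.} We claim that $\overline\Lambda_n$ is free at every prime $\mathfrak p\subset\overline E$ of height $\le1$. This is clear if $\overline E_{\mathfrak p}$ is regular. The only other case is $\mathfrak p=(s,t)$. The sequence $s,t$ is regular in $\mC$, with quotient $k$. Hence
\[\Tor_i^{\overline{\mC}}(k,\overline\Lambda_n)=\Tor_i^{\mC}(k,\Lambda_n)=0\qquad\text{for }i>2.\]
So $(\overline\Lambda_n)_{\mathfrak p}$ has finite projective dimension. It is torsion-free over a local ring of depth one, and is therefore free by the Auslander--Buchsbaum formula.

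Since $\Lambda_n/\pi^n$ is flat over $\mR/\pi^n$, it follows that it is locally free over $E$ on an open set $O\subset\Spec E$ whose complement has codimension $\ge2$. The ring $E$ is Cohen--Macaulay, so $\Gamma(O,\mO)=E$. In particular $O$ is connected, and the rank on $O$ is a constant $\ell_n$. Fix $j$. The characteristic polynomial of $w_j$ on $O$ is a monic polynomial
\[\chi_n\in E[\Theta]\]
of degree $\ell_n$. By Cayley--Hamilton, $\chi_n(y,w_j)$ kills $\Lambda_n/\pi^n$ over $O$. This module is an iterated extension of copies of $\overline\Lambda_n$, so it has no sections supported outside $O$. Therefore
\begin{equation}\label{CH}
\chi_n(y,w_j)\cdot(\Lambda_n/\pi^n)=0.
\end{equation}

\emph{Step 3: comparison of adjacent annuli.} Write $s',t'$ for the coordinates on the $(n+1)$-st annulus. On the common circle $|\hbar|=|\pi|^{n+1}$ we have
\[s=\pi s',\qquad t=1/s',\qquad t'=\pi t.\]
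Over this circle $N_n$ and $N_{n+1}$ become the same module. By Lemma \ref{flat}(i), $\Lambda_n$ and $\Lambda_{n+1}$ give two lattices in it.

Any lattice $\Lambda$ in this module has a characteristic polynomial for $w_j$ over the generic local ring of $(\mR/\pi^n)[t^{\pm1},Y]$, where $\Lambda/\pi^n$ is free. We claim that modulo $\pi^{n-1}$ it does not depend on $\Lambda$. It suffices to compare lattices $\Lambda\supset\Lambda'\supset\pi\Lambda$. Choose a basis $(e,e')$ of the localization of $\Lambda/\pi^n$ such that $(e,\pi e')$ spans the image of $\Lambda'$. The matrices of $w_j$ on the localizations of $\Lambda/\pi^n$ and $\Lambda'/\pi^{n-1}$ then have the shapes
\[\begin{pmatrix}\alpha&\beta\\ \pi\gamma&\gamma'\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}\alpha&\pi\beta\\ \gamma&\gamma'\end{pmatrix}.\]
These have the same characteristic polynomial, which proves the claim.

Hence $\ell_n=\ell_{n+1}$, and $\chi_n\equiv\chi_{n+1}$ modulo $\pi^{n-1}$ on the circle. Write uniquely
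\[\chi_n=A_n+P_n(s)+Q_n(t),\]
where $A_n\in(\mR/\pi^n)[Y,\Theta]$, and $P_n,Q_n$ are polynomials over this ring without constant term. Comparing powers of $s'$ gives
\[A_{n+1}\equiv A_n,\qquad P_{n+1}(s)\equiv P_n(\pi s),\qquad Q_n(t)\equiv Q_{n+1}(\pi t)\pmod{\pi^{n-1}}.\]
By the first congruence, $A_n$ converges to a monic polynomial $\chi^{(j)}\in\mR\langle Y\rangle[\Theta]$. By the second, $P_n\to0$. Iterating the third gives $Q_n\equiv0$ modulo $\pi^{n-1}$. So $\chi_n\to\chi^{(j)}$ uniformly as $n\to\infty$.

\vskip3pt
\emph{Step 4: passage to the limit.} Let $(z,\rho,\hbar)$ be a small occupied cell with $z\in\bT$, and let $\fb$ be its image in $T^*\bB$. Choose $n$ such that $\hbar$ lies in the $n$-th annulus. Then $\mW_n$ maps to $\mW_\fb$, and $W_\fb\otimes N_n\neq0$ by Lemma \ref{boxes}(i). Let $\Lambda_\fb$ be the lattice generated by the image of $\Lambda_n$.

Modulo $(\rho,\pi^n)$, the element $\chi_n(y,w_j)$ becomes the scalar $\chi_n(\hbar,y(z),w_j(z))$ in $\mW_\fb$. By \eqref{CH}, this scalar maps $\Lambda_\fb$ into $(\rho,\pi^n)\Lambda_\fb$. By Nakayama's lemma it has absolute value at most $\max(|\rho|,|\pi|^n)$. As $\rho\to0$ we have $n\to\infty$. Hence $\chi^{(j)}(y,w_j)$ vanishes on $\Ch_{\bU}(\mM)\cap\bT^-$.

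The common zero locus in $\bT$ of these $2d$ functions is finite over $\Sp K\langle Y\rangle$. So it has dimension at most $\delta$.
\end{proof}

\subsection{Multiplicities}

Let $\bT'$ be $\bT^-$ or $T^*\bU$. Let $Z\subset\bT'$ be a reduced Zariski closed subspace containing $\Ch_{\bU}(\mM)\cap\bT'$. Let $Z_1$ be an irreducible component of $Z$, of dimension $e$, and let $Z_1^\circ$ be its intersection with the smooth locus of $Z$. This is connected and dense in $Z_1$, cf. \cite{Co}.

A \emph{frame} is a pair $(z,g)$ with $z\in Z_1^\circ$ and $g\in GL_{2d}$, such that the first $e$ columns of $g$ span $T_zZ$. The frames form a torsor $\mathcal F\to Z_1^\circ$ under a parabolic subgroup, so $\mathcal F$ is smooth and connected. To a classical frame and scalars $\tau,\hbar$ we attach the box $\fb(z,g,\tau,\hbar)$ given by
\[(x,\hbar\partial)\mapsto(x,\xi)(z)+g\cdot(\tau^2a,\tau^3b),\qquad a=(a_1,\dots,a_e),\quad b=(b_1,\dots,b_{2d-e}).\]
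This box is thin in the directions normal to $Z$.

\begin{pro}\label{constant}
Let $S\to\mathcal F$ be a morphism from a smooth connected affinoid. There is $\tau_0>0$, and for each $0<\tau_1\le\tau_0$ there is $\hbar_0>0$, with the following property. Let $\fb=\fb(z,g,\tau,\hbar)$, where $(z,g)$ comes from a classical point of $S$, $\tau_1\le|\tau|\le\tau_0$ and $|\hbar|\le\hbar_0$. Then $\Supp M_\fb\subset\{b=0\}$, and the rank of $M_\fb$ over $L\langle a\rangle$ is the same for all these boxes.
\end{pro}
\begin{proof}
We may take all bounds in $|K^\times|$. Choose an affinoid $V=\{|\xi|\le r\}\subset\bT'$ containing the image of $S$, and generators $f=(f_1,\dots,f_m)$ of the ideal of $Z\cap V$. For small $\tau$ the boxes lie in $V$. Taylor's formula gives
\[f\big(z+g(\tau^2a,\tau^3b)\big)=\tau^3\Phi\,b+O(\tau^4),\]
uniformly on $S$ and for $|a|,|b|\le1$. Here $\Phi$ is a matrix over $\mO(S)$ which is injective at every point, and so has a left inverse. Choose $\tau_0$ so small that $|f|\le|\tau|^4$ forces $|b|<1$.

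Given $\tau_1$, the principle $(*)$ provides $0\ne\epsilon\in\pi\mR$ such that $|f|<\tau_1^4$ at the centres of occupied cells in $V$ of radius $|\epsilon|$. Choose $\hbar_0$ so small that the commutator matrices of all our boxes have norm at most $|\pi\epsilon^2|$. For any $0<\hbar_1\le\hbar_0$, consider the family of boxes over the smooth connected affinoid
\[S\times\{\tau_1\le|\tau|\le\tau_0\}\times\{\hbar_1\le|\hbar|\le\hbar_0\}.\]
Let $N$ be the base change of $\mM(\bU)$ to the Weyl algebra of this family. Suppose that some $b_i$ does not vanish on $\Supp N$. Then Lemma \ref{null} gives an occupied box at whose centre $|b_i|=1$, and which lies in the cell of radius $|\epsilon|$ with the same centre. This contradicts the choices of $\epsilon$ and $\tau_0$.

So $\Supp N\subset\{b=0\}$, and $N$ is finitely generated over the Weyl algebra in the variables $a$. The rank is constant by Lemmas \ref{rank} and \ref{boxes}(ii).
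\end{proof}

Since $\mathcal F$ is connected, this rank depends only on $\mM$ and $Z_1$. We call it the \emph{multiplicity} $\ell_{Z_1}(\mM)$. It is additive in exact sequences, by Lemma \ref{boxes}(ii).

The multiplicity is also independent of the chart. Indeed, a change of coordinates is linear on the box up to terms which are $O(\tau^4)$ for small $\hbar$. So it identifies the Weyl algebra of $\fb(z,g,\tau,\hbar)$ with that of the transformed frame, and preserves $a$ and $b$ modulo $\pi_L$. By Lemma \ref{trace}, the multiplicity is a length, which this identification preserves.

\begin{pro}\label{dichotomy}
\begin{itemize}
\item[(i)] If $\ell_{Z_1}(\mM)>0$, then $Z_1\subset\Ch_{\bU}(\mM)$ and $Z_1$ is involutive.
\item[(ii)] Let $\mM$ be pure of dimension $\delta\ge e$. If $\ell_{Z_1}(\mM)=0$ or $e<\delta$, then $\Ch_{\bU}(\mM)$ does not meet $Z_1^\circ$.
\end{itemize}
\end{pro}
\begin{proof}
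(i) Write $\ell=\ell_{Z_1}(\mM)$, and let $(z,g)$ be a classical frame. The boxes $\fb(z,g,\tau,\hbar)$ are occupied and shrink to $z$. So $z\in\Ch_{\bU}(\mM)$. Such points are dense in $Z_1$, which gives the inclusion.

The last $2d-e$ rows $\beta_i$ of $g^{-1}$ span the conormal space of $Z$ at $z$. In $W_\fb$ we have
\[[b_i,b_j]=\hbar\tau^{-6}\{\beta_i,\beta_j\},\]
while the commutators involving some $a_l$ are $O(\hbar\tau^{-5})$. Lemma \ref{trace} gives
\[|\ell\cdot\{\beta_i,\beta_j\}|=O(|\tau|).\]
The left hand side does not depend on $\tau$, and $\ell\neq0$ in $K$. Hence $\{\beta_i,\beta_j\}=0$. So $Z_1$ is involutive.

(ii) In both cases $\Supp M_\fb$ has dimension $<\delta$, by Lemma \ref{trace}. The module $M_\fb$ is $c$-pure by flatness, so it vanishes by Lemma \ref{pure}. Thus the boxes of Proposition \ref{constant} are not occupied.

Let $z_0\in Z_1^\circ$ be any point. Choose an affinoid neighbourhood $V$ of $z_0$ such that $S=Z\cap V$ lies in $Z_1^\circ$ and is defined by $2d-e$ equations $f$ with an invertible Jacobian minor. Then $\mathcal F$ has a section $g$ over $S$. Applying Proposition \ref{constant} to the connected components of $S$, we find $\tau$ and $\hbar_0$ such that no box $\fb(z,g(z),\tau,\hbar)$ with $z\in S$ and $|\hbar|\le\hbar_0$ is occupied.

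Suppose that $z_0\in\Ch_{\bU}(\mM)$. Then there are occupied cells of arbitrarily small radius, with centres in $V$ at which $|f|$ is arbitrarily small. By Hensel's lemma, such a centre is at distance $O(|f|)$ from a classical point $z\in S$. So one of these cells lies in a box $\fb(z,g(z),\tau,\hbar)$ with $|\hbar|\le\hbar_0$. That box is then occupied, a contradiction.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $\mM\in\mC_{\bX}$ be pure of dimension $\delta$, with $\dim\Ch(\mM)\le\delta$. Then $\Ch(\mM)$ is a Zariski closed involutive subvariety of pure dimension $\delta$. The multiplicity of $\mM$ along each of its components is positive.
\end{theorem}
\begin{proof}
Let $\bU$ be a chart, and let $Z$ be the Zariski closure of $\Ch_{\bU}(\mM)\cap\bT^-$ in $\bT^-$. By Propositions \ref{support} and \ref{equations}, $\dim Z\le\delta$. Let $Z_1$ be a component of $Z$. By minimality of $Z$, the set $\Ch_{\bU}(\mM)$ meets $Z_1^\circ$. By Proposition \ref{dichotomy}(ii), $Z_1$ has dimension $\delta$ and $\ell_{Z_1}(\mM)>0$. By part (i) of that proposition, $Z_1$ is involutive and contained in $\Ch_{\bU}(\mM)$.

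Hence $\Ch_{\bU}(\mM)\cap\bT^-=Z$. Scaling by powers of $\pi$ proves the theorem over $\bU$. Whether a classical point belongs to $\Ch_{\bU}(\mM)$ is decided in a small polydisc around it. So the subvarieties obtained for different charts have the same classical points on overlaps, and they glue.
\end{proof}

\section{Holonomic $\mD$-modules and duality}\label{sec5}

\begin{definition}
A module $\mM\in\mC_{\bX/G}$ is \emph{holonomic} if $\dim\Ch(\mM)\le d$.
\end{definition}

By Theorem \ref{basic}, the holonomic modules form a Serre subcategory of $\mC_{\bX/G}$ and are weakly holonomic. For the rest of this section $G=1$.

\begin{pro}\label{connection}
If $\Ch(\mM)$ lies in the zero section, then $\mM$ is an integrable connection.
\end{pro}
\begin{proof}
We work in a chart, with the modules $N_n$ over annuli from the proof of Proposition \ref{equations}. By Proposition \ref{support}, $N_n$ is finitely generated over $C\langle x\rangle$ for large $n$. Its fibres at $\hbar=\pi^n$ and $\hbar=\pi^{n+1}$ are $M_n$ and $M_{n+1}$. By Lemma \ref{rank}, these are finite $K\langle x\rangle$-modules of the same rank. They are projective, because they carry connections.

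The map $M_{n+1}\to M_n$ has dense image, so it is surjective, and hence bijective. Thus $\mM(\bU)=M_n$ is finite over $\mO(\bU)$. The coadmissible sheaf attached to such a module is the corresponding integrable connection, cf. \cite[Section 6.2]{SV}.
\end{proof}

Recall that $\mathbb D=\mathcal Hom_{\mO}(\Omega_{\bX},E^d(-))$ is an auto-duality of the category of weakly holonomic modules, on which $E^i=0$ for $i\ne d$ \cite[Section 7]{ABW}.

\begin{theorem}\label{holonomic}
Let $\mM\in\mC_{\bX}$ be holonomic.
\begin{itemize}
\item[(i)] $\Ch(\mM)$ is a conic Lagrangian subvariety with finitely many components $Z_i$. The \emph{characteristic cycle} $\CC(\mM)=\sum_i\ell_{Z_i}(\mM)Z_i$ has positive coefficients and is additive in exact sequences.
\item[(ii)] The length of $\mM$ in $\mC_{\bX}$ is at most $\sum_i\ell_{Z_i}(\mM)$.
\item[(iii)] $\mathbb D\mM$ is holonomic, and $\Ch(\mathbb D\mM)=\Ch(\mM)$.
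\item[(iv)] $\mM$ is an integrable connection on a dense Zariski open subset of $\bX$.
\end{itemize}
\end{theorem}
\begin{proof}
(i) By Theorem \ref{basic}(iv) and Bernstein's inequality \cite[Thm. 6.2]{ABW}, $\mM$ is pure of dimension $d$. So Theorem \ref{main} applies. There are finitely many components, because $\Ch(\mM)$ is conic and $\bX$ is quasi-compact. Multiplicities do not depend on the chart, so they are constant along global components. Their additivity was noted above.

(ii) A non-zero subquotient of $\mM$ is holonomic and has non-empty characteristic variety. By (i), its characteristic cycle is effective and non-zero.

(iii) By Theorem \ref{basic}(iii), $\Ch(E^d(\mM))=\Ch(\mM)$. In a chart, changing sides amounts to the anti-automorphism $\partial\mapsto-\partial$. This replaces the cell $(z,\rho,\hbar)$ by $(z,\rho,-\hbar)$, and so does not affect the characteristic variety.

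(iv) The projectivization of $\Ch(\mM)$ has dimension at most $d-1$ and is proper over $\bX$. Its image is Zariski closed and nowhere dense. Apply Proposition \ref{connection} to the affinoid subdomains of the complement.
\end{proof}

\section{Preservation of holonomicity and examples}\label{sec6}

\subsection{Extension}

For a coherent $\mD_{\bX}$-module $M$, let $\mathrm{Char}(M)$ be the characteristic variety defined by good filtrations, cf. \cite{MN}.

\begin{pro}\label{extension}
We have $\Ch(\Dc\otimes_{\mD}M)=\mathrm{Char}(M)$. In particular, the completion of a module of minimal dimension is holonomic.
\end{pro}
\begin{proof}
We work in a chart, with a good filtration given by generators $m_i$ of degrees $k_i$. Let $P$ be an operator of order $l$ whose symbol $f$ kills $\mathrm{gr}\,M$. Let $\fb=(z,\rho,\hbar)$ be a cell with $z$ in a fixed affinoid, and let $\Lambda\subset M_\fb$ be the lattice generated by the $\hbar^{k_i}m_i$. Then $\hbar^lP$ maps these generators into $O(\hbar)\Lambda$, and $\hbar^lP=f(z)+O(\rho)$ in $W_\fb$. If $\fb$ is occupied, then $|f(z)|=O(|\rho|)$ by Nakayama's lemma. This proves one inclusion.

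Conversely, let $z$ be a classical point of $\mathrm{Char}(M)$, and fix a small $\rho$. Choose a filtered free presentation $F_2\to F_1\to F_0$ of $M$ whose graded complex is a presentation of $\mathrm{gr}\,M$, exact at $F_1$. Base change it to $W_\fb$, rescale the bases by powers of $\hbar$ as above, and identify $W_\fb$ with a Tate algebra by means of ordered monomials. The resulting differentials $d_1^\hbar,d_2^\hbar$ converge in operator norm, as $\hbar\to0$, to the differentials $d^0_1,d^0_2$ of the graded complex on the polydisc. The limit complex is exact in the middle, and $d_1^0$ has a proper closed image.

By the open mapping theorem there is $\lambda\ge1$ such that every $m$ in the middle term can be written as
\[m=d^0_2m'+m'',\qquad\|m'\|\le\lambda\|m\|,\quad\|m''\|\le\lambda\|d_1^0m\|.\]
Fix $e\notin\mathrm{im}\,d_1^0$ and put $\epsilon=\max_i\|d_i^\hbar-d_i^0\|$. Suppose that $e=d_1^\hbar m$, with $m$ of minimal norm. Then $m-d_2^\hbar m'$ is another preimage of $e$, of norm at most $\lambda\max(\|e\|,\epsilon\|m\|)$. If $\lambda\epsilon<1$, this forces $\|m\|\le\lambda\|e\|$. Hence $\|e-d_1^0m\|\le\lambda\epsilon\|e\|$, which is impossible for small $\epsilon$.

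So $(z,\rho,\hbar)$ is occupied for all small $\hbar$, and $z\in\Ch(\Dc\otimes_{\mD}M)$. We conclude by density of classical points.
\end{proof}

\subsection{Modules generated by analytic vectors}

Let $v_1,\dots,v_r$ be vector fields on $\bX$ whose symbols $\sigma_i$ define a subvariety of $T^*\bX$ of dimension $\le d$. An example is a basis of the Lie algebra of an algebraic group acting with finitely many orbits on a flag variety. Fix $a\in\mathbb N$. Call a section $m$ of a coadmissible module \emph{analytic} if the set $\{(\pi^av_i)^jm:j\ge0\}$ is bounded for each $i$. The following result replaces the finite vectors of a Harish-Chandra sheaf by analytic ones.

\begin{pro}\label{HC}
Let $\mM\in\mC_{\bX}$. Suppose that the analytic sections generate a dense submodule of $\mM(\bU)$, for all charts $\bU$ in a finite covering. Then $\mM$ is holonomic, and hence of finite length.
\end{pro}
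\begin{proof}
Let $\fb=(z,\rho,\hbar)$ be a cell with $z$ in a fixed affinoid. In $W_\fb$ we have $\hbar v_i=\sigma_i(z)+O(\rho)$. Suppose that $|\sigma_i(z)|\ge\epsilon$, and that $\rho$ is small in terms of $\epsilon$. Then $\pi^av_i$ is invertible in $W_\fb$, and its inverse has norm at most $|\hbar\pi^{-a}|/\epsilon<1$. The image in $M_\fb$ of an analytic section $m$ satisfies
\[m=(\pi^av_i)^{-j}(\pi^av_i)^jm\longrightarrow0\qquad(j\to\infty).\]
These images generate $M_\fb$, so $M_\fb=0$. Hence every $\sigma_i$ vanishes on $\Ch(\mM)$.
\end{proof}

\subsection{Holonomicity and geometric induction}

Let $P\le G$ be closed and co-compact, and let $\ind_P^G:\mC_{\bX/P}\to\mC_{\bX/G}$ be the geometric induction functor of \cite{Ar2}.

\begin{pro}\label{induction}
We have $\Ch(\ind_P^G\mN)=G\cdot\Ch(\mN)$. In particular, $\ind_P^G$ preserves holonomicity.
\end{pro}
\begin{proof}
The local description of the functor, recalled in \cite[Section 6.4]{SV}, gives
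\[(\ind_P^G\mN)_{n,J}=\bigoplus_{s\in J\backslash G/P}D_n\otimes_{\Dc(\bU,\,J\cap sPs^{-1})}[s]\mN(s^{-1}\bU).\]
So a cell $\fb$ is occupied for $\ind_P^G\mN$ if and only if $s^{-1}\fb$ is occupied for $\mN$ for some $s\in G$. This proves the inclusion $\supset$.

Conversely, let $\fb_i$ be a net of occupied cells with radii tending to $0$ and centres $z_i\to z$. We may choose the corresponding elements $s_i$ in a compact set. After passing to a subnet, $s_i=h_is$ with $h_i\to1$. By continuity of the action, the $h_i$ eventually stabilize $\bU$ and converge to the identity in operator norm on $\mO(\bU)$. So $h_i^{-1}z_i\to z$, and the constant in Lemma \ref{change} can be chosen uniformly for the charts $x\circ h_i$. Hence $s^{-1}z\in\Ch(\mN)$.

The last assertion holds because automorphisms preserve the dimension of a point.
\end{proof}

\subsection{Two examples with an infinite group}

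Let $\bX=\Sp K\langle x,y\rangle$, with cotangent coordinates $\xi,\eta$. Let $G=\mathbb Z_p$ act by translations, with a generator $\gamma$ satisfying $\gamma x\gamma^{-1}=x+1$ and $\gamma y\gamma^{-1}=y$.

Induce the delta module at the origin from the trivial subgroup. By Propositions \ref{extension} and \ref{induction}, the result is holonomic, and its characteristic variety is the union of the cotangent fibres over $\mathbb Z_p\times\{0\}$. This set is not Zariski closed.

For the second example, let $\mM\in\mC_{\bX/G}$ be the module with one generator $e$ and the relations
\[(x+\partial_xy^2\gamma)\,e=0,\qquad\big(\partial_y-2(\partial_x-1)y\gamma\big)\,e=0.\]

\begin{pro}\label{counter}
The functions $\xi y$ and $\eta$ vanish on $\Ch(\mM)$, but their Poisson bracket $\pm\xi$ does not. In particular $\mM$ is holonomic, and $\Ch(\mM)$ is not involutive.
\end{pro}
\begin{proof}
Let $\fb=(z,\rho,\hbar)$ be a cell with $z\in\bT$. Let $J=p^m\mathbb Z_p$, with $m$ so large that $\gamma^{p^m}=\exp(p^m\partial_x)$ is a unit of $\mW_\fb$. The images $e_i$ of the $\gamma^ie$, for $i\in\mathbb Z$, generate a lattice $\Lambda$ in $M_{\fb,J}$. Multiply the relations by $\hbar\gamma^i$ and reduce modulo $\rho\Lambda$. We obtain
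\[\xi y^2\,e_{i+1}\equiv0,\qquad\eta\,e_i\equiv2\xi y\,e_{i+1},\]
where $\xi,y,\eta$ stand for their values at $z$. So $\xi y^2$ and $\eta^2$ map $\Lambda$ into $\rho\Lambda$. If $\fb$ is occupied, both have absolute value at most $|\rho|$. Since $\Ch(\mM)$ is conic, it lies in the surface $\{\xi y=\eta=0\}$.

Suppose that $\xi$ vanishes on $\Ch(\mM)$. Take $\hbar=\pi^{2n}$ with $n$ large, and then $m$ large. By Proposition \ref{support}, $(\hbar\partial_x)^je\to0$ in $M_{2n,J}$ as $j\to\infty$. Consider the commutative ring
\[\mathcal B=\mR\langle\Xi,Y\rangle[\gamma]\big/\big(\gamma^{p^m}-\exp(p^m\Xi/\hbar)\big).\]
It has a continuous derivation $\theta$ with $\theta\Xi=\hbar$, $\theta\gamma=\gamma$ and $\theta Y=0$. Let $\gamma$ act on $\mathcal B$ by multiplication, and put
\[x=-\theta-\Xi\gamma Y^2,\qquad y=\pi^nY,\qquad\hbar\partial_x=\Xi,\qquad\hbar\partial_y=\pi^n\big(\partial_Y+2(\Xi-\hbar)\gamma Y\big).\]
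These operators preserve $\mathcal B$. They satisfy $\gamma x\gamma^{-1}=x+1$ and the Weyl relations. The only relation which is not immediate is $[\partial_y,x]=0$, and it follows from $\theta((\Xi-\hbar)\gamma)=\Xi\gamma$. So $\mathcal B[1/\pi]$ is a Banach module over $D_{2n}\rtimes_JG$.

The vector $1$ satisfies both relations of $e$. Hence there is a continuous module homomorphism $M_{2n,J}\to\mathcal B[1/\pi]$ sending $e$ to $1$. But $(\hbar\partial_x)^j1=\Xi^j$ does not tend to zero. This is a contradiction.
\end{proof}

\end{document}
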